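\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\title{A Hereditary Ihara-Bass Inequality and Rapid Mixing\\ of the Hard-Core Model on Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

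\begin{abstract}
We show that all induced subgraphs of a sparse random graph simultaneously satisfy an inequality of Ihara-Bass type. The inequality corresponds to the non-backtracking operator that d'Orsi and Trevisan attach to a non-Boolean matrix.

We use it to prove that the Glauber dynamics for the hard-core model, on $G(n,d/n)$ and on random $d$-regular graphs with $d$ a large constant, has relaxation time $O(n)$ at every fugacity $\lambda\le c/\ln^2 d$. This covers random independent sets of every density up to $(1-o_d(1))\ln d/d$. Coja-Oghlan and Efthymiou proved exponentially slow mixing at density $(1+o_d(1))\ln d/d$, so the threshold density for Erd\H os-R\'enyi graphs is now determined to first order.

The earlier mixing results known to us require $\lambda=O(1/d)$ on $G(n,d/n)$ and $\lambda=O(1/\sqrt d)$ on random regular graphs. The second bound comes from the least adjacency eigenvalue, and a single star already prevents that approach from going further. We replace the eigenvalue by a semidefinite inequality with a degree-dependent diagonal, and we show that the dynamics itself pays for the diagonal.
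\end{abstract}

\tableofcontents

\section{Introduction}

Maintain an independent set in a random graph with $n$ vertices and average degree $d$, as follows. At each step pick a uniformly random vertex. Unless one of its neighbours is in the set, put it in with probability $\lambda/(1+\lambda)$ and leave it out otherwise. This is the \emph{Glauber dynamics}. Its stationary distribution, the \emph{hard-core model} at fugacity $\lambda$, gives each independent set $I$ a probability proportional to $\lambda^{|I|}$. For which $\lambda$ does the process reach equilibrium in polynomial time?

For worst-case graphs of maximum degree $d$, the answer is the tree uniqueness threshold, which is about $e/d$ \cite{Wei06,Sly10,ALO20,CLV21}. Random graphs are expected to behave much better. The comparison is clearest in terms of the \emph{density} $\alpha=\E|\bI|/n$ of a sample. At the uniqueness threshold the density is about $1/d$. Long-range correlations in the sense of reconstruction appear only near $\ln d/d$ \cite{BST16}, and this is also where the space of independent sets shatters into clusters. Coja-Oghlan and Efthymiou \cite{CE15} proved that, on Erd\H os-R\'enyi graphs with a fixed number of edges, the single-site dynamics needs exponential time at densities between $(1+o_d(1))\ln d/d$ and $(2-o_d(1))\ln d/d$. The matching positive statement, that it mixes rapidly up to the shattering density, was left open.

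For $G(n,d/n)$, a long line of work \cite{MS10,SSSY17,BGGS22} led to the theorem of Efthymiou and Feng \cite{EF23}, which gives rapid mixing below the uniqueness threshold. For random regular graphs, Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ25} passed that threshold and reached $\lambda\approx 1/(2\sqrt d)$. This is density $\ln d/(2d)$, half of the expected answer. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJM26} gave a short proof through a Bochner identity. These are the strongest mixing results known to us.

The Bochner identity shows where $1/\sqrt d$ comes from. Call a vertex \emph{free} if it can be added to the current independent set, and let $A_F$ be the adjacency matrix of the set $F$ of free vertices. The identity implies that the spectral gap of the continuous-time dynamics is at least
\begin{equation}\label{eq:old}
1+\lambda+\lambda\cdot\min_F\lambda_{\min}(A_F).
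\end{equation}
A vertex with $d$ free neighbours contributes an eigenvalue of about $-\sqrt d$, so \eqref{eq:old} is useless for $\lambda\gg1/\sqrt d$. On $G(n,d/n)$, whose maximum degree is unbounded, it is useless for every fixed $\lambda$.

\subsection{Our Results}

Throughout, $\bG$ is either $G(n,d/n)$ or a uniformly random $d$-regular graph on $n$ vertices. The degree $d$ is fixed, and ``with high probability'' refers to $n\to\infty$. We write $\gamma(G,\lambda)$ for the spectral gap of the continuous-time dynamics, defined in Section~\ref{sec:prelim}.

\paragraph{Rapid mixing.} Our main result replaces the power of $d$ by a power of $\ln d$.

\begin{theorem}[Rapid mixing on sparse random graphs]\label{thm:main}
There are absolute constants $c,d_0>0$ such that, for $d\ge d_0$, the following holds with high probability. For every nonempty induced subgraph $H$ of $\bG$ and every $0<\lambda\le c/\ln^2d$,
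\[\gamma(H,\lambda)\ge 1/2.\]
In particular, the Glauber dynamics on $\bG$ has relaxation time at most $4n$ and mixing time $O(n^2\ln(2/\lambda))$. If $\bG$ is regular, the mixing time is $O_{d,\lambda}(n\ln n)$.
\end{theorem}

Since the theorem covers induced subgraphs, self-reducibility \cite{JVV86} also gives an FPRAS for the partition function. In terms of density, it meets the lower bound of \cite{CE15}.

\begin{theorem}[Rapid mixing up to the shattering density]\label{thm:density}
For every $\eta\in(0,1)$ and $d\ge d_0(\eta)$, with high probability, the conclusions of Theorem~\ref{thm:main} hold for every $\lambda$ at which the hard-core model on $\bG$ has density at most $(1-\eta)\ln d/d$.
\end{theorem}

\paragraph{Non-backtracking spectra of induced subgraphs.} D'Orsi and Trevisan \cite{dOT22} associate a non-backtracking operator with every real symmetric matrix. Let $\kappa(G)$ be the infimum of all $\kappa\ge1$ such that, for every vertex set $F$, the operator associated with $A_F/\kappa$ has no real eigenvalue below $-1$. We show that a graph of maximum degree $\Delta$ with well-separated short cycles mixes rapidly for $\lambda\le c/(\kappa(G)\ln 4\Delta)$ (Corollary~\ref{cor:kappa}). We combine this with the following bound.

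\begin{theorem}[Hereditary Ihara-Bass inequality]\label{thm:kappa}
For $d\ge d_0$, with high probability $\kappa(\bG)\le C\ln d$, where $C$ is an absolute constant. Consequently, if $D_F$ is the degree matrix of $\bG[F]$, then for every vertex set $F$ and every $s\in(0,1]$,
\[A_F\succeq -sD_F-\frac{C\ln d}{s}\,\Id .\]
\end{theorem}

\paragraph{Certified mixing.} In a smaller range, the ordinary non-backtracking spectrum yields a proof of rapid mixing that can be checked on the given instance.

\begin{theorem}[Certificates of rapid mixing]\label{thm:cert}
For every $\delta\in(0,1)$ and $d\ge d_0(\delta)$, there is a polynomial-time algorithm that, given a graph $G$, either outputs ``fail'' or correctly asserts that $\gamma(G,\lambda)\ge\delta/4$ for all $\lambda\le(1-\delta)/(2\sqrt d)$. On $G(n,d/n)$ it fails with probability $o(1)$.
\end{theorem}

\subsection{Our Techniques}

We borrow the form of an inequality that d'Orsi and Trevisan \cite{dOT22}, building on Fan and Montanari \cite{FM17}, used to refute random CSPs. The norm of a very sparse matrix is ruined by a few heavy rows. Their Ihara-Bass formula instead gives a semidefinite inequality in which those rows affect only a diagonal matrix. That diagonal need not be small entry by entry, provided that the application sees it only through an average. For them the average is a trace. For us it will be an average along the dynamics.

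\paragraph{A toy problem.} Consider a star with centre $u$ and $k$ leaves. It mixes quickly for small constant $\lambda$, however large $k$ is \cite{EHSV23}. Yet \eqref{eq:old} fails once $\lambda\gg1/\sqrt k$, because of the configuration in which all vertices are free. Can the Bochner identity be made to see the right answer?

\paragraph{A solution to the toy problem.} The identity involves $\lambda\,g\tp A_Fg$, where $g_w$ is the discrete derivative of a test function at the vertex $w$. We dominate this form by a diagonal one, using
\[2\lambda|g_ug_w|\le \varepsilon\lambda k\,g_w^2+\frac{\lambda}{\varepsilon k}\,g_u^2\]
on every edge. The centre receives a total of $\lambda/\varepsilon$. Each leaf receives $\varepsilon\lambda k$, which is large, but only while $u$ is free. That state is rare and short-lived: it ends at rate $\lambda k$, as soon as a leaf is occupied. The second-derivative term of the identity, which \eqref{eq:old} discards, is large enough to absorb such a charge. We prove this as a Hardy-type inequality (Lemma~\ref{lem:hardy}). An analysis of stars also underlies recent work of Chen and Liu \cite{CL26} on colourings of graphs of girth five.

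\paragraph{From stars to induced subgraphs.} In a graph of degree $d$, this argument disposes of all edges at vertices with more than $k\approx\ln d/\lambda$ free neighbours. What remains is an induced subgraph of maximum degree $k$, which we must treat as adversarial. The Ihara-Bass inequality bounds its least eigenvalue from below by $-2\sqrt{\kappa k}$. So we need $\lambda\sqrt{\kappa k}\ll1$, which for $\kappa=O(\ln d)$ means $\lambda\ll1/\ln^2d$.

\paragraph{Bounding all induced subgraphs at once.} The ordinary non-backtracking matrix corresponds to $\kappa=1$. It cannot be controlled on all induced subgraphs, because some of them are bipartite of average degree $\Omega(\ln d)$ (Remark~\ref{rem:tight}). This is why we allow $\kappa>1$ in the inequality.

The trace bounds of \cite{BLM18,dOT22} fail with too large a probability for a union bound over subsets. So, for Theorem~\ref{thm:kappa}, we prove the semidefinite inequality directly and let the Ihara-Bass formula transfer it to the spectrum; the mixing argument uses only the inequality. The proof is a dyadic decomposition in the tradition of \cite{FKS89,FO05,BL06}. We run it with a self-normalized tail bound of the kind found in \cite{Del09}, and the empirical variance in that bound is exactly what produces the matrix $D_F$.

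\subsection{Perspective}

Our threshold is sharp to first order in the density, but not in the fugacity. The fugacities between $c/\ln^2d$ and powers of $\ln d$ all have density $(1+o_d(1))\ln d/d$, and we do not cover them. In particular we do not reach $\lambda=1$. We expect the bipartite subgraphs of Remark~\ref{rem:tight} to mix slowly for $\lambda\gg1/\ln d$, in which case no argument that covers all induced subgraphs can go past that point.

We have not optimized constants, and $d_0$ is large. Our comparisons with earlier work concern the Glauber dynamics only, and not counting algorithms based on zero-free regions.

\section{Preliminaries}\label{sec:prelim}

Random graphs and random sets are written in bold. For a graph $G=(V,E)$, let $\Gamma(u)$ be the neighbourhood of $u$, and let $\Gamma[u]=\Gamma(u)\cup\{u\}$. For $F\subseteq V$ we write $\deg_F(u)=|\Gamma(u)\cap F|$, and $A_F,D_F$ for the adjacency and degree matrices of $G[F]$. We omit the subscript when $F=V$. A graph is \emph{untangled} if every vertex lies in at most one triangle and any two vertices have at most two common neighbours.

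\subsection{The hard-core model}

Let $\bI$ have the hard-core distribution $\mu$. For an independent set $I$, let $F(I)$ be the set of vertices that are neither in $I$ nor adjacent to it. The continuous-time dynamics has generator
\[\cL f(I)=\sum_{v\in I}\big(f(I-v)-f(I)\big)+\lambda\sum_{v\in F(I)}\big(f(I+v)-f(I)\big).\]
It is irreducible and reversible with respect to $\mu$. Its Dirichlet form is $\cE(f)=-\E[f\cL f]$, and $\gamma(G,\lambda)$ is the smallest positive eigenvalue of $-\cL$.

The Glauber dynamics has the positive semidefinite transition matrix $\Id+\cL/((1+\lambda)n)$. Its relaxation time is therefore $(1+\lambda)n/\gamma$. Its mixing time is at most of the order of the relaxation time multiplied by $\ln(4/\min\mu)$. For $\lambda\le1$ we have $\min\mu\ge(\lambda/2)^n$.

Given $f$, define a vector $g=g(I)\in\mathbb R^V$ by $g_w(I)=f(I+w)-f(I)$ for $w\in F(I)$, and $g_w(I)=0$ otherwise. Inside expectations we write $F=F(\bI)$ and $g=g(\bI)$. For $z\notin\Gamma[w]$ put
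\[K_w(z)=\lambda\,\E\Big[\one\{w,z\in F\}\,\big(g_w(\bI+z)-g_w(\bI)\big)^2\Big].\]
Put $K_w(z)=0$ for $z\in\Gamma[w]$, and $K_w=\sum_zK_w(z)$. The next identity is known \cite{BCDP06,KKO13,GJM26}. A proof is in Appendix~\ref{sec:missing}.

\begin{fact}[Bochner identity]\label{fact:bochner}
We have $\cE(f)=\lambda\,\E\|g\|^2$ and
\[\E(\cL f)^2=\lambda\Big(\sum_wK_w+(1+\lambda)\,\E\|g\|^2+\lambda\,\E\, g\tp Ag\Big).\]
\end{fact}

If $\E(\cL f)^2\ge\gamma_0\,\cE(f)$ for every $f$, then $\gamma\ge\gamma_0$, as one sees by taking $f$ to be an eigenfunction.

\subsection{Random graphs}

We fix the parameters
\[n_0=\lceil 72\,n\ln d/d\rceil,\qquad b_0=\lceil3600\ln d\rceil .\]
The following first-moment estimates are standard. We prove them in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:sparse}
For $d\ge d_0$, with high probability:
\begin{enumerate}
\item[(i)] $\bG$ is untangled;
\item[(ii)] for all $T\subseteq U\subseteq V$ with $|T|\le n_0$, at most $b_0|U|$ edges of $\bG[U]$ meet $T$;
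\item[(iii)] for every $W$ with $|W|\le n_0$, the edges meeting $W$ can be oriented with all out-degrees at most $b_0$.
\end{enumerate}
\end{lemma}

In $G(n,d/n)$, the fraction of vertices of degree greater than $(1+\delta)d$ converges in probability to a Poisson tail, which is at most $e^{-\delta^2d/3}$ for $\delta\le1$. So for $d\ge d_0(\delta)$, with high probability, part (iii) applies to this set of vertices.

\section{Ihara-Bass inequalities for rescaled graphs}

Let $G$ have $n$ vertices and $m$ edges. On its $2m$ directed edges, let $B$ be the non-backtracking matrix and let $J$ be the matrix that reverses each edge. For $\kappa\ge1$ define
\[R_\kappa=\frac1\kappa(B+J)-J .\]
This is the operator that \cite{dOT22} associates with the matrix $A/\kappa$, and $R_1=B$. The next statement is a special case of their formula. This case also follows from the identity of Bartholdi \cite{Bar99}, and $\kappa=1$ is the classical one \cite{Bas92}.

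\begin{theorem}[Ihara-Bass formula for $A/\kappa$]\label{thm:ib}
For $s\in(0,1)$ let $H_s=A+sD+\kappa\frac{1-s^2}{s}\Id$. Then
\[\det(\Id+sR_\kappa)=(1-s^2)^{m-n}\det\Big(\frac s\kappa H_s\Big).\]
Consequently, if $R_\kappa$ has no eigenvalue in $(-\infty,-1/s]$, then $H_s\succ0$.
\end{theorem}
\begin{proof}
Let $S$ and $T$ be the $n\times2m$ incidence matrices of tails and heads. Then $T\tp S=B+J$, $ST\tp=A$ and $SJT\tp=D$. Also $\det(\Id-sJ)=(1-s^2)^m$ and $(\Id-sJ)^{-1}=(\Id+sJ)/(1-s^2)$. By Sylvester's determinant identity,
\[\det\Big(\Id-sJ+\frac s\kappa T\tp S\Big)=(1-s^2)^m\det\Big(\Id+\frac s\kappa\cdot\frac{A+sD}{1-s^2}\Big),\]
which is the formula. Under the last hypothesis, $H_t$ is nonsingular for all $t\in(0,s]$. It is positive definite for small $t$ and continuous in $t$, so $H_s\succ0$.
\end{proof}

\subsection{Hereditary bounds via the Ihara-Bass formula}

\begin{definition}
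$\kappa(G)$ is the infimum of all $\kappa\ge1$ such that, for every induced subgraph of $G$, the matrix $R_\kappa$ of that subgraph has no real eigenvalue below $-1$.
\end{definition}

\begin{lemma}\label{lem:equiv}
Consider the statement
\begin{equation}\label{eq:her}
A_F\succeq-sD_F-\frac\kappa s\,\Id\qquad\text{for all }F\subseteq V\text{ and all }s\in(0,1].
\end{equation}
It holds for $\kappa=\kappa(G)$. Conversely, if it holds for some $\kappa\ge1$, then $\kappa(G)\le4\kappa$.
\end{lemma}
\begin{proof}
For $s=1$ we have $A_F+D_F\succeq0$. For $s<1$, apply Theorem~\ref{thm:ib} to $G[F]$ along admissible values of $\kappa$ tending to $\kappa(G)$.

For the converse, fix $s\in(0,1)$ and let $a=s/(2-s)$, so that $1-a\le2(1-s)$. Then
\[A_F+sD_F=a(A_F+D_F)+(1-a)\Big(A_F+\frac s2D_F\Big)\succeq-\frac{4\kappa(1-s)}s\Id\succ-\frac{4\kappa(1-s^2)}s\Id .\]
By Theorem~\ref{thm:ib}, $-1/s$ is not an eigenvalue of the matrix $R_{4\kappa}$ of $G[F]$.
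\end{proof}

\begin{corollary}\label{cor:lmin}
If $G[F]$ has maximum degree at most $k$, then $\lambda_{\min}(A_F)\ge-2\sqrt{\kappa(G)k}$.
\end{corollary}
\begin{proof}
If $k\le\kappa(G)$, use $\lambda_{\min}(A_F)\ge-k$. Otherwise take $s=\sqrt{\kappa(G)/k}$ in \eqref{eq:her}.
\end{proof}

\section{From semidefinite inequalities to spectral gaps}

This section is deterministic. We say that a graph has a \emph{$(\Delta,b)$-exceptional set} $W$, where $\Delta,b\ge1$, if every vertex outside $W$ has degree at most $\Delta$, and the edges meeting $W$ can be oriented with all out-degrees at most $b$.

\begin{theorem}[Spectral gap criterion]\label{thm:criterion}
Let $G$ be untangled, with a $(\Delta,b)$-exceptional set $W$. Let $0<\lambda\le1$ and $k=3+3\ln(4\Delta)/\lambda$. Suppose that every induced subgraph of $G-W$ of maximum degree at most $k$ has least eigenvalue at least $-\varrho$, where $\varrho\ge0$. Then
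\[\gamma(G,\lambda)\ge1-\lambda\varrho-5\sqrt{\lambda(b+1)} .\]
\end{theorem}

\begin{corollary}\label{cor:kappa}
If $G$ is untangled and has a $(\Delta,b)$-exceptional set, then for $0<\lambda\le1$,
\[\gamma(G,\lambda)\ge1-5\sqrt{\lambda\,\kappa(G)\ln(4\Delta)}-5\sqrt{\lambda(b+1)} .\]
\end{corollary}
\begin{proof}
Take $\varrho=2\sqrt{\kappa(G)k}$, by Corollary~\ref{cor:lmin}, and use $\lambda k\le6\ln(4\Delta)$.
\end{proof}

The theorem rests on the following lemma. Let $\varphi(a)=\lambda(a+1)(1+\lambda)^{-a}$, and let $\varphi_k$ be the supremum of $\varphi(a)$ over integers $a\ge0$ with $a>k-3$.

\begin{lemma}[Hardy-type inequality]\label{lem:hardy}
Let $G$ be untangled and let $u,w$ be adjacent. For every $f$ and every $k\ge0$,
\[\E\Big[\one\{u\in F,\ \deg_F(u)>k\}\,\lambda\deg_F(u)\,g_w^2\Big]\le12\sum_{z\in\Gamma(u)}K_w(z)+6\varphi_k\,\E g_w^2 .\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
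We may assume $5\sqrt{\lambda(b+1)}<1$. Then $\varepsilon=\sqrt{\lambda/(6(b+1))}$ is at most $1/24$.

We first record that $\varphi_0\le1$ and $\varphi_k\le1/\Delta$. The first bound follows from $(1+\lambda)^a\ge1+\lambda a\ge\lambda(a+1)$. For the second, use $\lambda(a+1)\le4e^{\lambda a/4}$ and $(1+\lambda)^a\ge2^{\lambda a}\ge e^{2\lambda a/3}$. These give $\varphi(a)\le4e^{-\lambda a/3}$, which is at most $1/\Delta$ when $a>k-3$.

\emph{A diagonal lower bound.} Fix an independent set, with free set $F$, and let
\[F^\circ=\{u\in F\setminus W:\deg_F(u)\le k\}.\]
We orient every edge of $G[F]$ that is not inside $F^\circ$. An edge meeting $W$ keeps its fixed orientation. Any other such edge has an endpoint $u$ with $\deg_F(u)>k$, and we orient it towards such an endpoint. For an oriented edge $w\to u$,
\[2\lambda|g_ug_w|\le\varepsilon\lambda\deg_F(u)\,g_w^2+\frac{\lambda}{\varepsilon\deg_F(u)}\,g_u^2 .\]
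At most $\deg_F(u)$ edges enter $u$. The hypothesis applies to $G[F^\circ]$, and $g$ vanishes outside $F$. Hence
\begin{equation}\label{eq:pointwise}
\lambda\,g\tp Ag\ge-\Big(\lambda\varrho+\frac\lambda\varepsilon\Big)\|g\|^2-\varepsilon\sum_wg_w^2\sum_{u:\,w\to u}\lambda\deg_F(u).
\end{equation}

\emph{Averaging the diagonal.} Fix $w$. To each of its at most $b$ out-edges in the fixed orientation, apply Lemma~\ref{lem:hardy} with threshold $0$. If $w\notin W$, apply the lemma with threshold $k$ to each of its at most $\Delta$ edges that avoid $W$. Each neighbour $u$ is used at most once, and each $z\ne w$ lies in $\Gamma(u)$ for at most two neighbours $u$ of $w$. Therefore
\[\E\Big[g_w^2\sum_{u:\,w\to u}\lambda\deg_F(u)\Big]\le24K_w+6(b+1)\,\E g_w^2 .\]
Combining this with \eqref{eq:pointwise} and Fact~\ref{fact:bochner},
\[\frac1\lambda\E(\cL f)^2\ge(1-24\varepsilon)\sum_wK_w+\Big(1-\lambda\varrho-\frac\lambda\varepsilon-6\varepsilon(b+1)\Big)\E\|g\|^2 .\]
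The first term is nonnegative, and $\lambda/\varepsilon+6\varepsilon(b+1)=2\sqrt{6\lambda(b+1)}\le5\sqrt{\lambda(b+1)}$. Since $\cE(f)=\lambda\,\E\|g\|^2$, the theorem follows.
\end{proof}

\subsection{The Hardy-type inequality}

We begin with the case of independent coordinates.

\begin{lemma}\label{lem:product}
Let $\mathbf X\subseteq[a]$ contain each element independently with probability $\lambda/(1+\lambda)$. For a function $h$ on subsets of $[a]$, let $\mathcal D(h)=\lambda\,\E\sum_{z\notin\mathbf X}(h(\mathbf X+z)-h(\mathbf X))^2$. Then
\[\lambda(a+1)\,\E\big[\one\{\mathbf X=\emptyset\}h^2\big]\le4\mathcal D(h)+2\varphi(a)\,\E h^2 .\]
\end{lemma}
\begin{proof}
Expand $h=\sum_S\hat h(S)\chi_S$ in the orthonormal product basis. Then $\chi_S(\emptyset)^2=\lambda^{|S|}$ and $\mathcal D(h)=(1+\lambda)\sum_S|S|\hat h(S)^2$. Using $1/j\le2/(j+1)$,
\[\sum_{j\ge1}\binom aj\frac{\lambda^j}{j}\le2\sum_{j\ge0}\binom aj\frac{\lambda^j}{j+1}\le\frac{2(1+\lambda)^{a+1}}{\lambda(a+1)} .\]
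By Cauchy-Schwarz,
\[\big(h(\emptyset)-\E h\big)^2\le\mathcal D(h)\sum_{S\ne\emptyset}\frac{\lambda^{|S|}}{(1+\lambda)|S|}\le\frac{2(1+\lambda)^a}{\lambda(a+1)}\,\mathcal D(h).\]
Now use $h(\emptyset)^2\le2(h(\emptyset)-\E h)^2+2\E h^2$, and multiply by $\lambda(a+1)\Prob(\mathbf X=\emptyset)=\varphi(a)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hardy}]
Obtain $Z$ from $\Gamma(u)$ by removing $w$ and, if $u$ lies in a triangle, the other two vertices of that triangle. Then $Z$ is an independent set, $Z\cap\Gamma[w]=\emptyset$, and $|\Gamma(u)\setminus Z|\le3$.

Condition on $\bI\setminus Z=I_0$. This determines whether $w$ is free. If it is not, then $g_w=0$, so suppose that it is. Let $Z_0$ be the set of vertices of $Z$ with no neighbour in $I_0$, and let $a=|Z_0|$. Then $\mathbf X=\bI\cap Z$ is distributed on subsets of $Z_0$ as in Lemma~\ref{lem:product}, and $F\cap Z=Z_0\setminus\mathbf X$.

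If $u\in F$, then $\mathbf X=\emptyset$ and $\deg_F(u)\le a+3\le3(a+1)$. So
\[\one\{u\in F,\ \deg_F(u)>k\}\,\lambda\deg_F(u)\le3\lambda(a+1)\,\one\{a>k-3\}\,\one\{\mathbf X=\emptyset\}.\]
Apply Lemma~\ref{lem:product} to $h(X)=g_w(I_0\cup X)$ and average over $I_0$. The terms $\mathcal D(h)$ average to $\sum_{z\in Z}K_w(z)$, and the lemma follows.
\end{proof}

\section{Warm-up: certificates from the non-backtracking spectrum}

Before treating all induced subgraphs, we show what the Ihara-Bass formula gives when it is applied once, to the whole graph. We use the following result.

\begin{theorem}[\cite{BLM18}]\label{thm:blm}
Fix $d>1$. With high probability, the non-backtracking matrix of $G(n,d/n)$ has Perron eigenvalue $d+o(1)$, and all its other eigenvalues have modulus at most $\sqrt d+o(1)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Let $\Delta=(1+\delta)d$, and fix a rational number $\theta$ with $\sqrt d<\theta\le(1+\delta/4)\sqrt d$. Let $W$ be the set of vertices of degree greater than $\Delta$. The algorithm checks three conditions: that $G$ is untangled; that $W$ is $(\Delta,b_0)$-exceptional, which is a flow computation; and that
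\[A+\theta\,\Id+D/\theta\succeq0 .\]

Suppose that the checks succeed. Restricting the last inequality to vectors that vanish on $W$ shows that Theorem~\ref{thm:criterion} applies with $\varrho=\theta+\Delta/\theta\le(2+5\delta/4)\sqrt d$. For $\lambda\le(1-\delta)/(2\sqrt d)$ we get $\lambda\varrho\le1-3\delta/8$. Moreover $5\sqrt{\lambda(b_0+1)}\le\delta/8$ when $d$ is large. Hence $\gamma\ge\delta/4$.

On $G(n,d/n)$, the first two checks succeed with high probability by Lemma~\ref{lem:sparse} and the observation after it. By Theorem~\ref{thm:blm}, with high probability $B$ has no eigenvalue in $(-\infty,-\theta]$. Theorem~\ref{thm:ib}, with $\kappa=1$ and $s=1/\theta$, then gives the third.
\end{proof}

\section{A hereditary inequality for sparse random graphs}

We now prove Theorem~\ref{thm:kappa}. Let $p=d/n$ in the regular model and $p=d/(n-d)$ for $G(n,d/n)$. Besides Lemma~\ref{lem:sparse}, we need two properties of $\bG$. The first says that large sets do not have too few edges.

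\begin{lemma}\label{lem:dense}
For $d\ge d_0$, with high probability, all $T\subseteq U\subseteq V$ with $|T|\ge n_0$ satisfy $\sum_{u\in T}\deg_U(u)\ge p|T||U|/6$.
\end{lemma}

The second controls one dyadic scale. Let $\mathcal Z$ be the set of vectors $z\in\mathbb R^V$ with entries in $\{0\}\cup\{\pm2^i:i=0,1,\dots\}$. For $z\in\mathcal Z$, let $\mathcal P(z)$ be the set of unordered pairs of distinct vertices with $\min(|z_u|,|z_w|)=1$. Define
\begin{gather*}
Y(z)=-\sum_{\{u,w\}\in\mathcal P(z)}z_uz_w(A_{uw}-p),\qquad
Q(z)=\sum_{\{u,w\}\in\mathcal P(z)}z_u^2z_w^2(A_{uw}+p),\\
t(z)=4\max(|\supp z|,n_0)\ln d+\sum_{u\in\supp z}\log_2|z_u| .
\end{gather*}

\begin{lemma}[Self-normalized bound]\label{lem:selfnorm}
For $d\ge d_0$, with high probability, for all $z\in\mathcal Z$ and all powers of two $\sigma\in[n^{-2},1]$,
\[2Y(z)\le\sigma Q(z)+2t(z)/\sigma .\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
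Assume the conclusions of Lemmas~\ref{lem:sparse}, \ref{lem:dense} and \ref{lem:selfnorm}. Fix a power of two $\sigma\in[n^{-2},1]$. We claim that if $g$ has support $F$ and each nonzero $|g_u|$ is a power of two, then
\begin{equation}\label{eq:dyadic}
-g\tp Ag\le8\sigma\,g\tp D_Fg+\frac{2b_0}\sigma\|g\|^2 .
\end{equation}

For $x\in\{2^j:j\in\mathbb Z\}$, let $U_x=\{u:|g_u|\ge x\}$. Summing geometric series gives
\begin{equation}\label{eq:geom}
\sum_xx^2|U_x|=\frac43\|g\|^2,\qquad\sum_xx^2\sum_{u\in U_x}\log_2\frac{|g_u|}x=\frac49\|g\|^2 .
\end{equation}
Let $T$ consist of the $\min(n_0,|F|)$ vertices with the largest values of $|g_u|$, with ties broken arbitrarily. Let $g'$ be the restriction of $g$ to $F\setminus T$.

\emph{Edges meeting $T$.} For an edge $uw$ of $\bG[F]$ with $|g_u|\ge|g_w|=x$, use $2|g_ug_w|\le\sigma g_u^2+x^2/\sigma$. If the edge meets $T$, then it lies in $U_x$ and meets $T\cap U_x$. By Lemma~\ref{lem:sparse}(ii), there are at most $b_0|U_x|$ such edges for each $x$. By \eqref{eq:geom}, the edges meeting $T$ contribute to $-g\tp Ag$ at most
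\begin{equation}\label{eq:top}
\sigma\,g\tp D_Fg+\frac{4b_0}{3\sigma}\|g\|^2 .
\end{equation}
This proves \eqref{eq:dyadic} if $T=F$, so assume $T\ne F$. Then $|T|=n_0$.

\emph{The other edges.} Let $X$ be the set of values taken by $|g_u|$ on $F\setminus T$. For $x\in X$, let $z^x\in\mathcal Z$ be the restriction of $g/x$ to $U_x\setminus T$. Each pair $\{u,w\}\subseteq F\setminus T$ belongs to exactly one set $\mathcal P(z^x)$, namely the one with $x=\min(|g_u|,|g_w|)$. Hence
\begin{align}
-g'{}\tp Ag'&=2\sum_{x\in X}x^2Y(z^x)+p\|g'\|^2-p\Big(\sum_ug'_u\Big)^2\nonumber\\
&\le\sigma\sum_{x\in X}x^2Q(z^x)+\frac2\sigma\sum_{x\in X}x^2t(z^x)+\|g\|^2 .\label{eq:rest}
\end{align}
For $x\in X$ we have $T\subseteq U_x$, and so $\max(|\supp z^x|,n_0)\le|U_x|$. By \eqref{eq:geom},
\[\sum_{x\in X}x^2t(z^x)\le6\ln d\cdot\|g\|^2 .\]
For the variances,
\[\sum_{x\in X}x^2Q(z^x)=\sum_{\{u,w\}\subseteq F\setminus T}\max(g_u^2,g_w^2)(A_{uw}+p)\le g\tp D_Fg+p|F|\,\|g'\|^2 .\]
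To bound the last term, let $T_y=\{u:g_u^2>y\}$ for $y\ge0$. Whenever $T_y\setminus T$ is nonempty, $T_y$ contains $T$, so Lemma~\ref{lem:dense} applies to $T_y\subseteq F$. Therefore
\[g\tp D_Fg=\int_0^\infty\sum_{u\in T_y}\deg_F(u)\,dy\ge\frac{p|F|}6\int_0^\infty|T_y\setminus T|\,dy=\frac{p|F|}6\|g'\|^2 .\]
So \eqref{eq:rest} is at most $7\sigma\,g\tp D_Fg+(12\ln d+1)\|g\|^2/\sigma$. Adding \eqref{eq:top} proves \eqref{eq:dyadic}.

\emph{General vectors.} Let $F$ be arbitrary and let $g$ be supported in $F$. As in \cite{BL06}, round each nonzero $|g_u|$ independently to one of the two nearest powers of two, preserving its mean and the sign of $g_u$. Since $A$ has zero diagonal, the mean of $g\tp Ag$ is preserved. Each $g_u^2$ grows by a factor of at most $4$. Degrees in $\supp g$ are at most degrees in $F$, so \eqref{eq:dyadic} gives
\[A_F\succeq-32\sigma D_F-\frac{8b_0}\sigma\Id .\]
Given $s\in[1/n,1]$, choose $\sigma\in(s/64,s/32]$. We obtain \eqref{eq:her} with $\kappa=512b_0$. For $s<1/n$ that inequality is trivial, because $\|A_F\|\le n$. Lemma~\ref{lem:equiv} now gives $\kappa(\bG)\le2048b_0$, as well as the last assertion of the theorem.
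\end{proof}

\subsection{Tail bounds}

We prove the two lemmas in a Poisson model. Let $\bP$ be the multigraph with $\mathrm{Poisson}(p)$ edges between each pair of vertices and $\mathrm{Poisson}(p/2)$ loops at each vertex, all independent. The next lemma is proved in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:transfer}
Let $d\ge d_0$ and let $n$ be large. For every $U$ with $|U|\ge n_0$ and every set $\mathcal A$ of multigraphs on $U$,
\[\Prob(\bG[U]\in\mathcal A)\le d^{|U|}\,\Prob(\bP[U]\in\mathcal A).\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Fix $T\subseteq U$ with $|T|\ge n_0$, and let $r=|U|$. In $\bP[U]$, the number of non-loop edges meeting $T$ is Poisson with mean $m\ge p|T|r/3\ge24r\ln d$. It is smaller than $m/2$ with probability at most $e^{-m/8}\le d^{-3r}$. There are at most $(2en/r)^r\le d^r$ pairs $(T,U)$ with $|U|=r$. By Lemma~\ref{lem:transfer}, the failure probability is at most $\sum_{r\ge n_0}d^{-r}=o(1)$.
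\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:selfnorm}]
For every real $a$ we have $e^{a-a^2/2}\le1+a+a^2/2$. So, if $\xi$ is $\mathrm{Poisson}(p)$,
\[\E\exp\Big(a(\xi-p)-\frac{a^2}2(\xi+p)\Big)=\exp\Big(p\Big(e^{a-a^2/2}-1-a-\frac{a^2}2\Big)\Big)\le1 .\]
Apply this with $a=-\sigma z_uz_w$ to the pairs in $\mathcal P(z)$. By independence and Markov's inequality, in $\bP$,
\[\Prob\big(\sigma Y(z)-\sigma^2Q(z)/2>t(z)\big)\le e^{-t(z)} .\]

Now fix $j=|\supp z|$ and let $r=\max(j,n_0)$. The event depends only on the edges inside a set of $r$ vertices, so passing from $\bP$ to $\bG$ costs a factor $d^r$. There are at most $(en/r)^r\le d^r$ supports of size $j$. For each support,
\[\sum_ze^{-t(z)}\le d^{-4r}\Big(2\sum_{i\ge0}e^{-i}\Big)^j\le d^{-3r}.\]
Summing over $j$ and $\sigma$, the failure probability is $O(n\ln n)\cdot d^{-n_0}=o(1)$.
\end{proof}

\begin{remark}\label{rem:tight}
For $G(n,d/n)$, Theorem~\ref{thm:kappa} is tight up to the constant. Split the vertices into two halves. With high probability each half contains an independent set of size $\lfloor n\ln d/(2d)\rfloor$ \cite{Fri90}. Choose these sets before exposing the edges between the halves. Their union $F$ then induces a bipartite graph of average degree $k=(1+o(1))\ln d/2$. Testing \eqref{eq:her} at $s=1/2$ on the $\pm1$ vector of the bipartition gives $\kappa(\bG)\ge k/4$.
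\end{remark}

\section{Rapid mixing up to the shattering density}

For the bound $O(n\ln n)$ we use the theorem of Chen, Liu and Vigoda, specialized to the hard-core model.

\begin{theorem}[\cite{CLV21}]\label{thm:clv}
Let $G$ have $n$ vertices and maximum degree at most $\Delta$. Suppose that, for the hard-core model at fugacity $\lambda$ on every induced subgraph of $G$, the covariance matrix $\Sigma$ of the variables $\one\{v\in\bI\}$ satisfies $\Sigma\preceq C\,\mathrm{diag}(\Sigma)$. Then the Glauber dynamics on $G$ has mixing time $O_{\Delta,\lambda,C}(n\ln n)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be the set of vertices of degree greater than $2d$; it is empty in the regular model. By Lemma~\ref{lem:sparse} and Theorem~\ref{thm:kappa}, with high probability $\bG$ is untangled, $W$ is $(2d,b_0)$-exceptional, and $\kappa(\bG)\le C\ln d$. All three properties pass to induced subgraphs. By Corollary~\ref{cor:kappa}, every nonempty induced subgraph $H$ satisfies
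\[\gamma(H,\lambda)\ge1-5\sqrt{C\lambda\ln d\cdot\ln(8d)}-5\sqrt{\lambda(b_0+1)} .\]
This is at least $1/2$ when $\lambda\le c/\ln^2d$ and $c$ is small. The bounds on the relaxation and mixing times follow from Section~\ref{sec:prelim}.

For the last assertion, fix $H$ and let $\pi_v=\Prob(v\in\bI)=\lambda\Prob(v\in F)$. Note that $\pi_v\le1/2$. For $f(I)=\sum_{v\in I}a_v$,
\[\mathrm{Var}f\le2\cE(f)=2\sum_va_v^2\pi_v\le4\sum_va_v^2\pi_v(1-\pi_v).\]
So Theorem~\ref{thm:clv} applies with $C=4$.
\end{proof}

It remains to convert fugacity into density. We use the local argument of Davies, Jenssen, Perkins and Roberts \cite{DJPR18}.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The density is increasing in $\lambda$. It therefore suffices to show that the density $\alpha$ at $\lambda=c/\ln^2d$ exceeds $(1-\eta)\ln d/d$.

Let $u$ be a vertex in no triangle, and condition on $\bI\setminus\Gamma[u]$. Let $a$ be the number of neighbours of $u$ with no neighbour in this set. The conditional partition function is $\lambda+(1+\lambda)^a\le(1+\lambda)^{a+1}$. So, conditionally, $u$ is occupied with probability at least $\lambda e^{-\lambda(a+1)}$, and the mean number of occupied neighbours of $u$ is at least $\lambda a/(1+\lambda)^2$. With $\pi_v=\Prob(v\in\bI)$, Jensen's inequality gives
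\[\pi_u\ge\lambda\exp\Big(-\lambda-(1+\lambda)^2\sum_{w\in\Gamma(u)}\pi_w\Big).\]

With high probability, $n-o(n)$ vertices lie in no triangle. Also, for large $d$, the vertices of degree greater than $d+d^{2/3}$ have total degree at most $n$ with high probability. Then $\sum_w\deg(w)\pi_w\le(d+d^{2/3})\alpha n+n$. Averaging over $u$ and applying Jensen's inequality again,
\[\alpha\ge(1-o(1))\,\lambda\exp\Big(-\lambda-(1+o(1))(1+\lambda)^2\big((d+d^{2/3})\alpha+1\big)\Big).\]
If $\alpha\le(1-\eta)\ln d/d$ and $d\ge d_0(\eta)$, then the right-hand side is at least $\frac12\lambda d^{-1+\eta/2}$. This exceeds $\ln d/d$, a contradiction.
\end{proof}

\appendix
\section{Missing proofs}\label{sec:missing}

We use the fact that a uniform $d$-regular graph is the configuration model conditioned on being simple, an event whose probability is bounded below in terms of $d$ \cite{Bol80}.

\begin{proof}[Proof of Fact~\ref{fact:bochner}]
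Write $\nabla_wh(I)=h(I+w)-h(I)$ for $w\in F(I)$. Since $\mu(I+w)=\lambda\mu(I)$,
\[-\E[h\,\cL f]=\lambda\,\E\sum_{w\in F}g_w\nabla_wh .\]
Taking $h=f$ gives the first identity.

For the second, take $h=-\cL f$. Let $\cL^w$ be the generator on $G-\Gamma[w]$. For $w\in F(I)$ we have $F(I+w)=F(I)\setminus\Gamma[w]$. Subtracting the expression for $\cL f(I)$ from the one for $\cL f(I+w)$ gives
\[\nabla_w(-\cL f)(I)=g_w(I)-\cL^wg_w(I)+\lambda\sum_{v\in\Gamma[w]}g_v(I).\]
Conditioned on $w\in F$, the set $\bI$ has the hard-core distribution on $G-\Gamma[w]$. The first identity, applied to that graph, gives $-\E[\one\{w\in F\}\,g_w\cL^wg_w]=K_w$. Now multiply the last display by $\lambda g_w$, sum over $w\in F$, and take expectations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
In both models, any $m\le dn/4$ given edges are all present with probability at most $C_d(2d/n)^m$. In the configuration model this holds because the probability is at most $d^{2m}/\big((dn-1)(dn-3)\cdots(dn-2m+1)\big)$.

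(i) A graph that is not untangled has a subgraph with at most five vertices and more edges than vertices. The expected number of such subgraphs is $O_d(1/n)$.

(ii) Fix $T\subseteq U$ with $|U|=r$ and $|T|\le n_0$. At most $r\min(r,n_0)$ pairs in $U$ meet $T$, and $b_0r\le dn/4$ for large $d$. So the probability that $b_0r$ of these pairs are edges is at most
\[C_d\Big(\frac{2ed\min(r,n_0)}{nb_0}\Big)^{b_0r}\le C_d\min\Big(\frac1e,\frac{dr}n\Big)^{b_0r}.\]
There are at most $(2en/r)^r$ choices of $(T,U)$. For $r\ge n/d^2$, the union bound gives $C_d(2ed^2e^{-b_0})^r\le C_d2^{-r}$. For $r<n/d^2$ we have $dr/n\le\sqrt{r/n}$, and it gives at most $C_d(r/n)^r$. The sum over $r$ is $o(1)$.

(iii) A graph has an orientation with out-degrees at most $b_0$ if and only if every vertex set $U$ spans at most $b_0|U|$ edges \cite{Hak65}. Apply this to the edges meeting $W$, using (ii) with $T=W\cap U$.
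\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
For $p=d/(n-d)$, conditioning $\bP$ on being simple gives $G(n,d/n)$. The conditioning event has probability bounded below in terms of $d$, so the lemma follows in this case.

Let $p=d/n$. Then $\bP$ is obtained by drawing $\mathrm{Poisson}(dn/2)$ edges with independent uniform endpoints. Given its degree sequence, it is the configuration model. The conditional law of $\bP[U]$ depends only on the degrees in $U$ and on the total degree. Let $\Omega$ be the event that there are $dn/2$ edges and that all degrees in $U$ equal $d$. Given $\Omega$, the multigraph $\bP[U]$ has the same law as in the $d$-regular configuration model.

Given that there are $dn/2$ edges, the degrees are distributed as independent $\mathrm{Poisson}(d)$ variables conditioned on having sum $dn$. Moreover $\Prob(\mathrm{Poisson}(m)=m)\ge1/(3\sqrt m)$ for every integer $m\ge1$. Hence
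\[\Prob(\Omega)\ge\frac{(3\sqrt d)^{-|U|}}{9dn}.\]
Conditioning on simplicity costs a further constant factor. Since $|U|\ge n_0=\Omega_d(n)$, the total factor is at most $d^{|U|}$ for $d\ge36$ and $n$ large.
\end{proof}

\end{document}
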